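\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{fact}[teo]{Fact}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[teo]{Definition}
\newtheorem{exa}[teo]{Example}

\newcommand{\sX}{\mathscr{X}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cH}{\overline{\mathcal H}}
\newcommand{\cP}{\overline{\mathcal P}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Diff}{\operatorname{Diff}}

\begin{document}

\title[Moduli of varieties with isolated singularities]{Complete moduli for varieties with isolated singularities and a pluricanonical form}
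\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The moduli spaces of stable curves and stable varieties allow only semi-log canonical singularities. We show that, for varieties equipped with a pluricanonical form, it is enough to impose this restriction along the zero locus of the form. The resulting moduli spaces are projective in every dimension, and every isolated complete intersection singularity occurs in one of them. Scaling the form defines an action of $\Gm$. When the zeros of the form are marked, its quotients give a complete wall-crossing of Hassett--Keel type with explicit stability conditions. For curves of genus one these quotients are Smyth's compactifications. The same construction applies to all strata of abelian differentials, and to Calabi--Yau pairs of any dimension.
\end{abstract}
\maketitle

\section*{Introduction}

The Hassett--Keel program seeks to describe birational models of $\overline M_g$ as moduli spaces of curves with worse than nodal singularities. With this in view, Casalaina-Martin and Laza \cite{CML} asked how a moduli space of curves with a given class of singularities, if one were constructed, would be related to $\overline M_g$. They gave a local answer for ADE singularities. The global spaces have been found one step at a time. The log canonical models $\overline M_g(\alpha)$ have been described for $\alpha>2/3-\epsilon$ \cite{HH,AFS}, and completely for $g\le 4$ (see \cite{ADLW,TV}). Smyth \cite{Smy1,Smy2} treated pointed curves of genus one. For varieties of log general type in higher dimension, the wall-crossings of \cite{ABIP,MZ} vary the boundary, and the singularities remain semi-log canonical (slc).

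This leads to the following question: \emph{Is there a uniform construction, in all dimensions, of complete moduli spaces of varieties with bad isolated singularities, together with a description of their relation to the moduli of stable varieties?} We show that there is, provided that one keeps track of a pluricanonical form.

Consider a reduced projective scheme $X$ with a boundary $\Delta$ and a log $m$-canonical form $\eta$. We call $(X,\Delta,\eta)$ a \emph{stable triple} if $K_X+\Delta$ is ample and $(X,\Delta)$ is slc \emph{in a neighborhood of the zero locus of $\eta$}. Outside this neighborhood $K_X+\Delta$ is trivialized by $\eta$, and no further condition is imposed (Definition \ref{dfntriple}). We attach two numbers to such a triple (Definition \ref{dfnlc}). The \emph{core volume} $c$ is the volume of the union of the components on which $\eta\ne0$. The \emph{level} $\ell$ is the amount of volume lost by passing to a log resolution. For a curve with boundary in its smooth locus, $\ell=\sum_p(\mu_p-1)$, where the $\mu_p$ are the Milnor numbers of the singular points.

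\begin{mainthm}
Let $T$ be a variety parameterizing triples $(X,\Delta,\eta)$, where $(X,\Delta)$ is a normal stable pair of dimension $n\ge1$ and volume $v$, and $\eta$ is a nonzero section of $m(K_X+\Delta)$.
\begin{enumerate}
\item The stable triples that are limits of the triples $(X,\Delta,s\eta)$, $s\in\bC^*$, form a proper Deligne--Mumford stack $\cH$. Its coarse moduli space $\overline H$ is projective.
\item Suppose that the zeros of $\eta$ lie in $\lfloor\Delta\rfloor$ for the general member of $T$. Then for every $t\in(0,v)$ outside a finite set, the triples in $\cH$ with
$$\ell<t<c,$$
with $\eta$ taken up to a scalar, form a proper Deligne--Mumford stack $\cP(t)$. Its coarse moduli space is a projective GIT quotient of $\overline H$ by $\Gm$. For small $t$ the underlying pairs are stable. For $t$ close to $v$ the form vanishes on no component.
\end{enumerate}
\end{mainthm}

The two parts are proved in Theorems \ref{teoproper}, \ref{teoproj} and \ref{teovgit}. The locus $\eta=0$ in $\overline H$ is the usual compactification by stable pairs, and stable reduction is the flow $\eta\to0$. This gives a simultaneous stable reduction, at the level of coarse moduli, for families with isolated singularities in any dimension (Corollary \ref{corres}).

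For curves, part (1) has the following concrete form (Corollary \ref{corhodge}). \emph{The pairs $(C,\eta)$, where $C$ is a smoothable Gorenstein curve of genus $g\ge2$ with $\omega_C$ ample and $\eta\in H^0(\omega_C)$ vanishes at no singular point other than a node, form a proper Deligne--Mumford stack with projective coarse space.}

We do not construct the models $\overline M_g(\alpha)$ themselves, since the form is part of our moduli problem. In many cases, however, the general pair determines $\eta$ up to a scalar. This holds for pointed curves of genus one, for Calabi--Yau manifolds with an ample divisor, and for hypersurfaces of general type in $\bP^n$. The spaces $\cP(t)$ are then birational models of the moduli space of pairs itself.

\subsection*{Outline of the paper}
Section \ref{secprel} collects the results on stable pairs that we use, and defines stable triples. In Section \ref{secuniq} we show that limits are unique. In Section \ref{secexist} we construct them. The idea is to adjoin $\eta$ to the log canonical ring of the stable limit and normalize. The main point is that every new component of the special fiber is a log canonical place, so that the polarization is still the log canonical class. Properness is deduced in Section \ref{secstack} and projectivity is proved in Section \ref{secproj}. The $\Gm$-action is studied in Section \ref{secvgit}. Section \ref{secex} contains examples and a comparison with earlier work.

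\subsection*{Notation and conventions}
We work over $\bC$. Varieties are irreducible, and boundaries have rational coefficients. An \textbf{alteration} is a projective, surjective, generically finite morphism from a smooth variety. We write $\bP(W)$ for the space of rank one quotients of $W$. The letter $R$ denotes a discrete valuation ring essentially of finite type over $\bC$, with uniformizer $\pi$ and fraction field $\bK$. Special fibers carry the subscript $0$. We use the same letter for a horizontal divisor on different birational models. For the terminology of pairs see \cite{Kol13,Kol23}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Stable pairs and stable triples}\label{secprel}

\subsection{Stable pairs}
A family $f:(X,\Delta)\to B$ is \emph{locally stable} if $f$ is flat, $K_{X/B}+\Delta$ is $\bQ$-Cartier, and the fibers are slc. It is \emph{stable} if moreover $f$ is projective and $K_{X/B}+\Delta$ is $f$-ample.

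\begin{fact}\label{factksba}
Let $B$ be smooth.
\begin{enumerate}
\item The family $f$ is locally stable if and only if $(X,\Delta+f^*H)$ is slc for every simple normal crossing divisor $H\subset B$. If $f$ is flat, $K_{X/B}+\Delta$ is $\bQ$-Cartier, and a fiber $(X_b,\Delta_b)$ is slc at a point, then $f$ is locally stable near that point \cite[Theorem 4.54, Corollary 4.55]{Kol23}.
\item A stable family over a dense open subset of a projective variety extends to a stable family after an alteration. The extension is unique \cite[Theorems 4.1, 4.8]{Kol23}.
\item If $f$ is stable and $B$ is projective, then $f_*\sO_X(e(K_{X/B}+\Delta))$ is a nef vector bundle for all sufficiently divisible $e$ \cite[Theorem 1.11]{Fuj}.
\item If $f$ is stable of relative dimension $d$, then $f_*(K_{X/B}+\Delta)^{d+1}$ is the pull-back of an ample $\bQ$-divisor on the projective coarse moduli space of stable pairs \cite{KP,PX}.
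\end{enumerate}
\end{fact}

By (1) and adjunction, the normalization of an irreducible component of $X$, of the conductor, or of $\lfloor\Delta\rfloor$ in a stable family over a smooth base, taken with the different, is again a stable family. We will also use the properness of the stack of branchvarieties, in the following form.

\begin{fact}[{\cite[Theorem 0.4]{AK}}]\label{factak}
Let $W$ be a vector bundle on a projective variety $B$, and let $X^\circ\subset\bP(W)$ be a flat family of $n$-dimensional varieties over a dense open subset of $B$. After an alteration of $B$, it extends to a finite morphism $X\to\bP(W)$, where $X\to B$ is flat with reduced fibers of pure dimension $n$. The same holds over $R$ after a finite extension.
\end{fact}

\subsection{Stable triples}
Fix positive integers $m\mid N$. Following Koll\'ar, we encode the boundary by a map to a line bundle. A \emph{framed scheme} is a reduced projective scheme $X$ of pure dimension $n$, with an ample line bundle $L$ and homomorphisms
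$$\varphi_j:(\Omega^n_X)^{\otimes (N-jm)}\to L,\qquad 0\le j\le N/m .$$
We write $\varphi=\varphi_0$ and $\sigma=\varphi_{N/m}\in H^0(X,L)$. Since $L$ is torsion free, each $\varphi_j$ is determined at the generic points of $X$. By the representability of Hilbert schemes and Hom schemes, flat families of framed schemes form an algebraic stack $\mathfrak F$, locally of finite type and with affine diagonal.

\begin{dfn}[Stable triple]\label{dfntriple}
A framed scheme is a \textbf{stable triple} if there are an open subset $X'\supset\{\sigma=0\}$, a boundary $\Delta$ on $X'$, and a rational $m$-canonical form $\eta$ such that:
\begin{enumerate}
\item $(X',\Delta)$ is slc;
\item $\varphi$ induces an isomorphism $\omega_{X'}^{[N]}(N\Delta)\cong L|_{X'}$;
\item $\varphi_j(\alpha)=\varphi(\alpha\,\eta^j)$ for all $j$.
\end{enumerate}
It is an \textbf{lc triple} if $X$ is normal and one can take $X'=X$.
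\end{dfn}

The set $X\setminus X'$ is complete and lies in the affine scheme $\{\sigma\neq0\}$, so it is finite. Near this set $L$ is trivialized by $\sigma=\eta^{N/m}$. Thus the framed scheme is determined by $(X,\Delta,\eta)$. The group $\Gm$ acts on $\mathfrak F$ by $\varphi_j\mapsto s^j\varphi_j$, that is, by $\eta\mapsto s\eta$. The integer $N$ will always be sufficiently divisible, depending on $T$.

\begin{exa}\label{exaiso}
Let $(X,\Delta)\to B$ be a flat projective family with reduced fibers over a smooth base, with $K_{X/B}+\Delta$ $\bQ$-Cartier and relatively ample. Suppose that it is locally stable outside a closed subset that is finite over $B$. Locally on $B$, and for $m$ sufficiently divisible, some $\eta$ vanishes nowhere on this subset. We obtain a family of stable triples. By finite determinacy, every isolated complete intersection singularity occurs in such a family with smooth general fiber.
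\end{exa}

\subsection{Orders of forms}
Let $E$ be a component of the special fiber of a normal model $\mathscr Y$ over $R$, and let $u$ be a rational $e$-canonical form on the generic fiber. We write $\ord_Eu$ for the order along $E$ of $u$, viewed as a section of $e(K_{\mathscr Y/R}+E-\mathscr Y_0)$. This is additive in $u$. If $E$ has multiplicity one, it is the usual order of vanishing. For any other normal model $\sX$:
\begin{equation}\label{eqnord}
\parbox{0.85\linewidth}{if $u$ generates $e(K_{\sX/R}+\Delta)$ at the center of $E$, then $\frac1e\ord_Eu$ is the log discrepancy of $E$ with respect to $(\sX,\Delta+\sX_0)$.}
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Uniqueness of limits}\label{secuniq}

\begin{lem}\label{lemopen}
Let $X\to B$ be a family of framed schemes over a smooth variety or over $\Spec R$, whose generic fiber is an lc triple. Suppose that the fiber $X_b$ is a stable triple. Then over a neighborhood of $b$:
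\begin{enumerate}
\item $X$ is normal, and $\varphi$ induces $\omega^{[N]}_{X/B}(N\Delta)\cong L$, where $\Delta$ is the closure of the generic boundary;
\item $(X,\Delta)\to B$ is locally stable near $\{\sigma=0\}$, and all fibers are stable triples.
\end{enumerate}
\end{lem}

\begin{proof}
Normality follows from Serre's criterion, since the fibers are reduced and the generic fiber is normal. Every component of $X_b$ meets $\{\sigma=0\}$, as $L$ is ample. So $\varphi$ is an isomorphism at the generic points of $X_b$, and hence at the generic points of the nearby fibers. This proves (1).

At a codimension one point of $X_b'$ the sheaf $\omega_{X/B}$ is invertible. There $\varphi$ is a section of $L\otimes\omega_{X/B}^{-N}$ with divisor $N\Delta$, and its restriction to $X_b$ has divisor $N\Delta_b$. Hence $\Delta$ avoids the nodes of $X_b'$ and restricts to $\Delta_b$. By Fact \ref{factksba}(1) the family is locally stable near $X_b'$. Since $\{\sigma=0\}$ is proper over $B$, (2) follows.
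\end{proof}

\begin{pro}\label{prouniq}
Let $\sX^1$ and $\sX^2$ be families of stable triples over $R$ whose generic fibers are lc triples. Every isomorphism of the generic fibers extends to an isomorphism $\sX^1\cong\sX^2$.
\end{pro}

\begin{proof}
Let $F$ be a component of $\sX^2_0$, with center $p$ on $\sX^1$. We claim that a local generator $s$ of $L_1$ at $p$ has $\ord_Fs\ge0$. If $\sigma(p)\ne0$ we can take $s=\sigma$, which is a section of $L_2$. If $\sigma(p)=0$, then $(\sX^1,\Delta+\sX^1_0)$ is log canonical at $p$ by Lemma \ref{lemopen}, and the claim follows from \eqref{eqnord}.

Since $L_2\cong\omega^{[N]}_{\sX^2/R}(N\Delta)$, we get $H^0(\sX^1,L_1^r)\subseteq H^0(\sX^2,L_2^r)$ for all $r$. By symmetry the section rings are equal. The maps $\varphi_j$ agree because they agree on the generic fiber.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Existence of limits}\label{secexist}

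Put $Z=\frac1m\operatorname{div}\eta\sim_\bQ K_X+\Delta$. In this section we assume that the general member of $T$ satisfies the following condition for some rational $\beta\ge0$:
\begin{equation}\label{eqnstar}
(X,\Delta+\beta Z)\text{ is log canonical and }\operatorname{Supp}Z\subseteq\lfloor\Delta+\beta Z\rfloor.
\end{equation}
In part (2) of the Main Theorem this holds with $\beta=0$. By Bertini's theorem it holds with $\beta=m$ when $\eta$ is a general section of a very ample $m(K_X+\Delta)$. The general case is reduced to this one in Section \ref{secstack}.

\subsection{Varying the boundary}
By Fact \ref{factksba}(2) there is a smooth projective variety $S_0$, with a dense open subset $S_0^\circ$ dominating $T$, such that the family of pairs $(X,\Delta+\beta Z)$ over $S_0^\circ$ extends to a stable family $X^\beta\to S_0$.

\begin{lem}\label{lemchamber}
For every rational $b\in[0,\beta]$, the family $(X,\Delta+bZ)$ extends to a stable family $X^b\to S_0$. There are rational numbers $0=b_0<\dots<b_k=\beta$ such that $X^b=X^{(j)}$ is independent of $b\in(b_j,b_{j+1})$. There are birational morphisms from $X^{(j)}$ to $X^{b_j}$ and to $X^{b_{j+1}}$, crepant for $\Delta+b_jZ$ and $\Delta+b_{j+1}Z$ respectively.
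\end{lem}

\begin{proof}
On closed subintervals of $(0,\beta]$ this is the wall-crossing theorem of Meng and Zhuang \cite[Theorems 1.1, 1.2]{MZ}. It remains to treat small $b$.

Let $Y\to X^\beta$ be a small modification on which $Z$ is $\bQ$-Cartier \cite[Proposition 19]{Kol18}. Then $(Y,\Delta+bZ)\to S_0$ is locally stable for all $b\in[0,\beta]$. By \cite[Theorem 1.5]{MZ}, a $(K_Y+\Delta)$-MMP over $S_0$ ends with a good minimal model $Y'$. Its ample model $X^0$ is a stable family by Fact \ref{factksba}(1). For small $\epsilon>0$ the steps of this MMP are also negative for $K_Y+\Delta+\epsilon Z$.

The map $Y'\to X^0$ is an isomorphism over the generic point of $S_0$, and all log canonical centers of $(Y',\Delta+\epsilon Z)$ dominate $S_0$. So this pair has a log canonical model over $X^0$ \cite[Theorem 1.1]{HX}. On this model $K+\Delta$ is pulled back from $X^0$, and $Z$ is ample over $X^0$. It is therefore $X^b$ for all small $b>0$.
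\end{proof}

We also put $X^{(k)}=X^\beta$. For $0\le j\le k$ define
$$e_j=\frac{N}{1+b_j},\qquad L_j=\sO_{X^{b_j}}\bigl(e_j(K_{X^{b_j}/S_0}+\Delta+b_jZ)\bigr),\qquad W_j=f_*L_j .$$
We choose $N$ so that the $e_j$ are multiples of $2m$, the $L_j$ are relatively very ample without higher direct images, and the $W_j$ are nef. Put $e_{k+1}=0$ and $W_{k+1}=\sO_{S_0}$. Thus $N=e_0>\dots>e_{k+1}=0$.

Over $S_0^\circ$, multiplication by $\eta^{(N-e_j)/m}$ identifies $L_j$ with $L=\omega^{[N]}(N\Delta)$ for $j\le k$. It sends the generator of $W_{k+1}$ to $\sigma$. We regard elements of $W_j$ as sections of $L$ in this way. They embed the family over $S_0^\circ$ in $\bP(W)$, where
$$W=W_0\oplus\dots\oplus W_{k+1}.$$
We call the section of $\bP(W)$ on which $W_0,\dots,W_k$ all vanish the \emph{vertex}.

\subsection{The limit over a discrete valuation ring}
Let $\Spec R\to S_0$ send the generic point into $S_0^\circ$. Write $\sX^b$ and $\sX^{(j)}$ for the pull-backs of $X^b$ and $X^{(j)}$. We may multiply $\eta$ by any element of $\bK^*$; this changes the embedding in $\bP(W)$ but not the families $\sX^b$. After a finite extension of $R$, Fact \ref{factak} extends the embedding to a finite map $\sX\to\bP(W)_R$ with $\sX_0$ reduced. Then $\sX$ is normal. Put $L=\sO_\sX(1)$, and let $\Sigma\subset\sX_0$ be the preimage of the vertex. It is a finite set, disjoint from $\{\sigma=0\}$.

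\begin{pro}\label{proexist}
We have $L\cong\omega_{\sX/R}^{[N]}(N\Delta)$, and $(\sX,\Delta+\sX_0)$ is log canonical outside $\Sigma$. Hence $\sX_0$ is a stable triple.

Moreover, let $F$ be a component of $\sX_0$, and let $J$ be the set of $j$ such that $W_j$ does not vanish on $F$. Then one of the following holds.
\begin{enumerate}
\item $J=\{0\}$, $\ord_F\eta>0$, and $F$ is a component of $\sX^0_0$.
\item $J$ is an interval with at least two elements, and $\ord_F\eta=0$. If $j,j+1\in J$, then $F$ is a log canonical place of $(\sX^{(j)},\Delta+b_jZ+\sX^{(j)}_0)$. Its center is a component of $\sX_0^{(j)}$, of the double locus of $\sX_0^{(j)}$, or, if $j=k$, of $\lfloor\Delta+\beta Z\rfloor\cap\sX_0^{(j)}$.
\end{enumerate}
\end{pro}

\begin{proof}
\emph{Step 1: products.} By \eqref{eqnord}, an element of $W_j$ has the form $u\,\eta^{(N-e_j)/m}$, where $u$ is an $e_j$-canonical form with $\ord_Eu\ge0$ for all vertical divisors $E$. It follows that for $i<j<l$ and positive integers $p,q$ with $pe_i+qe_l=(p+q)e_j$,
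\begin{equation}\label{eqnprod}
W_i^{\,p}\,W_l^{\,q}\subseteq H^0(\sX^{b_j},L_j^{p+q}).
\end{equation}

Fix $F$ and put $w=\frac1m\ord_F\eta$. For $j\le k$, let $a_j\ge0$ be the log discrepancy of $F$ with respect to $(\sX^{b_j},\Delta+b_jZ+\sX_0^{b_j})$. Put $a_{k+1}=0$. The least order along $F$ of an element of $W_j$ is
$$o_j=e_ja_j+(N-e_j)w .$$
A generator of $L$ along $F$ has order $o=\min_jo_j$, and $J=\{j:o_j=o\}$. By \eqref{eqnprod}, $po_i+qo_l\ge(p+q)o_j$, so $J$ is an interval. To prove that $L\cong\omega^{[N]}_{\sX/R}(N\Delta)$ we must show that $o=0$. Note that $F\to\bP(\bigoplus_{j\in J}W_j)$ is finite.

\emph{Step 2: the case $J=\{j\}$.} Here $j\le k$, and the center of $F$ on $\sX^{b_j}$ has dimension $n$. So $F$ is a component of $\sX_0^{b_j}$. It is then also a component of the special fibers of $\sX^{(j)}$ and, if $j>0$, of $\sX^{(j-1)}$. By crepancy, $o_l=(N-e_l)w$ for $|l-j|\le1$. The inequality $o_j<o_{j+1}$ gives $w>0$. If $j>0$, the inequality $o_j<o_{j-1}$ would give $w<0$. Thus $j=0$ and $o=0$.

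\emph{Step 3: the case $j,j+1\in J$.} Let $Y$ be the center of $F$ on $\sX^{(j)}$, with generic point $y$. Choose $s_j\in W_j$ and $s_{j+1}\in W_{j+1}$ of order $o$ along $F$. They generate the pull-backs of $L_j$ and, if $j<k$, of $L_{j+1}$ at $y$. Put $h=s_{j+1}/s_j$, and let $\bar h\in\bC(F)$ be its residue.

We claim that $\bC(F)$ is algebraic over $\bC(Y)(\bar h)$. For $s\in W_j$ or $s\in W_{j+1}$, the residue of $s/s_j$ lies in this field. For $s\in W_l$ with $l>j+1$, \eqref{eqnprod} shows that $s_j^ps^q/s_{j+1}^{p+q}$ is regular at $y$ for suitable $p,q>0$. For $l<j$ the same is true of $s^ps_{j+1}^q/s_j^{p+q}$. So in all cases a power of the residue of $s/s_j$ lies in $\bC(Y)(\bar h)$. The claim follows because $F\to\bP(W)$ is finite.

Therefore either $Y$ is a component of $\sX^{(j)}_0$, or $Y$ is a divisor in $\sX^{(j)}_0$ and $\bar h$ is transcendental over $\bC(Y)$. Suppose the latter. Near $y$, the function $h$ has no horizontal zeros or poles if $j<k$. If $j=k$, its horizontal divisor is supported on $Z$. Suppose that $\sX^{(j)}_0$ is smooth at $y$ and that $h$ has no horizontal divisor there. Then $h$ is a unit times a power of $\pi$, hence a unit, and $\bar h\in\bC(Y)$. This is impossible, so two cases remain.
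\begin{itemize}
\item The point $y$ is a node of the special fiber. No boundary passes through $y$, and \'etale locally the total space is $xx'=\pi^d$.
\item We have $j=k$, and $y\in Z$ is a smooth point of the special fiber. By \eqref{eqnstar} and log canonicity, the boundary at $y$ is a single smooth branch $\{x=0\}$ of coefficient one, transverse to the fiber.
\end{itemize}
In both cases the pair is toroidal at $y$, and $h$ is a unit times a monomial $x^a\pi^i$. This monomial has order zero along $F$, and its residue is transcendental over $\bC(Y)$. On the toric blow-up given by the ray $(\ord_Fx,\ord_F\pi)$, the center of $F$ is therefore the generic point of the exceptional divisor. So $F$ is a log canonical place.

We conclude in all cases that $a_j=a_{j+1}=0$. Now $o_j=o_{j+1}$ gives $w=0$, and so $o=0$.

\emph{Step 4: singularities.} Let $E$ be a vertical divisor over $\sX$ whose center is not in $\Sigma$. At the center, $L$ is generated by some $s=u\,\eta^{(N-e_j)/m}\in W_j$ with $j\le k$. Since $\sigma/s$ is regular there,
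$$\ord_Es=\ord_Eu+\Bigl(1-\frac{e_j}N\Bigr)\ord_E\sigma\ \ge\ \Bigl(1-\frac{e_j}N\Bigr)\ord_Es .$$
Thus $\ord_Es\ge0$. The generic fiber is log canonical, so by \eqref{eqnord} the pair $(\sX,\Delta+\sX_0)$ is log canonical outside $\Sigma$. By Fact \ref{factksba}(1), $\sX_0$ is slc outside $\Sigma$. Finally, the maps $\varphi_j$ extend to the normal scheme $\sX$, because $\ord_F\eta\ge0$ for all $F$.
\end{proof}

\subsection{A complete family}
Apply Fact \ref{factak} to the family $(X,\Delta,s\eta)$ over $S_0^\circ\times\Gm\subset S_0\times\bP^1$. We obtain an alteration $S\to S_0\times\bP^1$ and a finite map $X\to\bP(W)_S$, where $X$ is flat over $S$ with reduced fibers. Let $S^\circ\subset S$ be the preimage of $S_0^\circ\times\Gm$, and put $L=\sO_X(1)$.

\begin{cor}\label{corfamily}
The family $X\to S$ is a family of stable triples.
\end{cor}

\begin{proof}
The scheme $X$ is normal. By Proposition \ref{proexist}, the maps $\varphi_j$ extend over the codimension one points of $S$. Hence they extend over $S$. Every point of $S$ lies on a curve meeting $S^\circ$, and we apply the proposition to its normalization.
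\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The moduli stack}\label{secstack}

We return to an arbitrary $T$ as in the Main Theorem. Consider the closure in $\mathfrak F$ of the image of $T\times\Gm$, with its reduced structure. Let $\cH$ be the set of stable triples in this closure.

\begin{teo}\label{teoproper}
The set $\cH$ is open in the closure, and it is a proper Deligne--Mumford stack.
\end{teo}

\begin{proof}
Openness follows from Lemma \ref{lemopen}, applied to a resolution of a smooth chart of the closure.

Let $U\to\cH$ be a smooth chart. The morphism $U\times_{\cH}U\to U\times U$ is affine and of finite type. Since the two projections to $U$ are smooth, the pairs of isomorphic lc triples are dense in its source. It suffices to check the valuative criterion of properness with the generic point in a dense open subset, and this is Proposition \ref{prouniq}. So the diagonal of $\cH$ is finite. Hence $\cH$ is separated and Deligne--Mumford.

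Assume \eqref{eqnstar}. Corollary \ref{corfamily} gives a dominant morphism $S\to\cH$ from a projective variety. Since $\cH$ is separated, this morphism is surjective, and $\cH$ is proper.

In general, shrink $T$ and choose $e$ so that $em(K_X+\Delta)$ is very ample without higher cohomology. Let $T'\to T$ be the total space of its direct image, with the zero section removed. The general member of $T'$ satisfies \eqref{eqnstar}. We obtain a proper stack $\cH'$ with a surjection $S'\to\cH'$, and $\eta\mapsto\eta^e$ maps $T\times\Gm$ to $\cH'$. So there is a smooth projective $S$ mapping to $S'$, with a dense open subset dominating $T\times\Gm$, compatibly with the maps to $\cH'$. By Lemma \ref{lemopen}, the total space over $S$ is normal and $L\cong\omega^{[N]}(N\Delta)$. The form $\eta$ is regular in codimension one because its power $\sigma$ is. So all the $\varphi_j$ extend, and we conclude as before.
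\end{proof}

In the last step, the morphism $\cH\to\cH'$ is finite, since $\eta^e$ determines $\eta$ up to finitely many choices. We write $\overline H$ for the coarse moduli space of $\cH$. It is an irreducible proper algebraic space.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Projectivity}\label{secproj}

Choose $r$ so that $L^r$ and $L^{r+1}$ are very ample, without higher cohomology, for every triple in $\cH$. Define
$$\kappa=\frac{1}{N^{n+1}}\langle L,\dots,L\rangle,\qquad \lambda=\det f_*L^r+\det f_*L^{r+1},$$
where $\langle L,\dots,L\rangle$ is the Deligne pairing, of class $f_*(L^{n+1})$. These are $\bQ$-line bundles on $\overline H$, and $\kappa$ extends the CM class of stable pairs. In general $\kappa$ is not ample, because it is constant on families of crimpings of a fixed normalization. The class $-\lambda$ detects these.

\begin{teo}\label{teoproj}
The class $\kappa$ is nef, and $\kappa-\epsilon\lambda$ is ample on $\overline H$ for $0<\epsilon\ll1$.
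\end{teo}

By the finiteness of $\cH\to\cH'$ we may assume \eqref{eqnstar}. On the family of Corollary \ref{corfamily}, the line bundle $L$ is a quotient of the nef bundle $f^*W$. So $L$ and $\kappa$ are nef. The main step is the following.

\begin{pro}\label{probig}
Let $B\to S$ be a morphism from a smooth projective variety, such that $B\to\overline H$ is generically finite onto its image. Then $\kappa-\epsilon\lambda$ is big on $B$ for $0<\epsilon\ll1$.
\end{pro}

\begin{proof}
We may replace the bases below by alterations. We use the following observation twice. Let $g$ be a morphism of projective varieties, and let $A$ be an ample $\bQ$-divisor on its target such that $\kappa-g^*A$ is pseudo-effective. If $\Theta$ is big on the components of a general fiber of $g$, then $\Theta+ag^*A$ is big for $a\gg0$. Hence $\kappa+\epsilon\Theta$ is big for small $\epsilon>0$.

\emph{Step 1: $\kappa$ controls the strata of the stable limits.} We may assume that the components $X_i$ of $X_B$ have geometrically irreducible generic fibers. Choose $\Spec R\to S$ sending its generic point into $S^\circ$ and its closed point to the generic point of the image of $B$, with finite residue field extension. Proposition \ref{proexist} then gives the following, after an alteration of $B$.

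For each $X_i$ we obtain one or more subvarieties $Y\subset X^b_B$ dominated by $X_i$. Each $Y$ is a component of $X^b_B$, of its double locus, or of its reduced boundary. In case (1) of the proposition we take $b=0$. In case (2) we take one $Y\subset X^{(j)}_B$ for each pair $j,j+1\in J$, with $b\in(b_j,b_{j+1})$ if $j<k$ and $b=\beta$ if $j=k$. For every $j\le k$ such that $W_j$ does not vanish on $X_i$, the map $X_i\dashrightarrow\bP(W_j)$ factors through one of these $Y$.

Let $d$ be the relative dimension of $Y$, and let $(Y^\nu,\Diff)\to B$ be the stable family obtained from it by adjunction. Take a resolution $\tilde X_i$ of $X_i$ that maps to $Y$. Let $H$ be the pull-back to $\tilde X_i$ of $\frac N{1+b}(K_{X^b_B/B}+\Delta+bZ)$. It is a convex combination of classes $L_j$ with $j\in J$, and each of these is the moving part of a subsystem of $|L|$ over $B$. So $H$ is nef and $L-H$ is $\bQ$-effective. Therefore
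$$f_*(L^{n+1})-f_*(H^{d+1}\cdot L^{n-d})$$
is pseudo-effective, where the products are taken on $\tilde X_i$. By the projection formula, the second term is a positive multiple of $f_*(K_{Y^\nu/B}+\Diff)^{d+1}$.

Let $g$ be the map from $B$ to the product of the moduli spaces of all these pairs $(Y^\nu,\Diff)$. By Fact \ref{factksba}(4), $\kappa-g^*A$ is pseudo-effective for some ample $A$. It thus suffices to prove the proposition for a component $Q$ of a general fiber of $g$.

\emph{Step 2: $X_Q$ maps to a fixed projective space.} After an alteration of $Q$, all the families $(Y^\nu,\Diff)$ are products. The different is effective and depends affine linearly on $b$ in a closed chamber. So its support at an endpoint lies in its support at an interior point, and it is a product there too. By adjunction, $L_j|_{Y^\nu}$ is then pulled back from the fiber, for each $j$ associated with $Y$. Restriction to these $Y$ gives a map from $W_j$ to a trivial bundle on $Q$.

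A nonzero map from a nef bundle to $\sO_Q$ is surjective. Hence the image of $W_j$ is a trivial bundle $V_j\otimes\sO_Q$. The kernel vanishes on every $X_i$, and so on the reduced scheme $X_Q$. Thus $X_Q\to\bP(W)$ factors through a finite map
$$X_Q\to\bP(V)\times Q,\qquad V=V_0\oplus\dots\oplus V_k\oplus\bC,$$
and $L$ is pulled back from $\bP(V)$. On $Q$, the class $\kappa$ is now the pull-back of an ample class on the Chow variety of $\bP(V)$. By the observation above, it suffices to show that $-\lambda$ is big on a component $Q'$ of a general fiber of the Chow map.

\emph{Step 3: the normalization is constant over $Q'$.} Over $Q'$ the image of $X_q$ in $\bP(V)$ is constant. Let $\tilde X$ be the normalization of $X_{Q'}$. A general linear projection gives a finite map $p:\tilde X\to\bP^n\times Q'$ with $L=p^*\sO_{\bP^n}(1)$.

The map $\varphi$ is an isomorphism at the generic points of all fibers. So it identifies $L$ with $N(K_{\tilde X/Q'}+D)$ for a horizontal $\bQ$-divisor $D$. On a general fiber, $D$ is the different of a one-parameter family as in Lemma \ref{lemopen}, so $D$ is effective \cite[Proposition 4.5]{Kol13}. Let $\operatorname{Ram}$ be the ramification divisor of $p$. By the Hurwitz formula, the effective divisor $p_*(\operatorname{Ram}+D)$ is $\bQ$-linearly equivalent to a multiple of $\sO_{\bP^n}(1)$. Its support is therefore of the form $\Gamma\times Q'$.

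So $p$ is \'etale over $(\bP^n\setminus\Gamma)\times Q'$. After a finite cover of $Q'$ we get $\tilde X=\tilde X_0\times Q'$, with $L$ and $D$ pulled back from $\tilde X_0$. Since $Q'$ is projective, $\varphi$ and $\eta$ are pulled back as well.

\emph{Step 4: crimping.} Every fiber $X_q$ is reduced and is dominated by $\tilde X_0$. Hence $f_*L^r$ is a subbundle of $H^0(\tilde X_0,L^r)\otimes\sO_{Q'}$, and likewise for $r+1$. We obtain a morphism from $Q'$ to a product of two Grassmannians, under which $-\lambda$ is the pull-back of an ample class. For general $q$, the two subspaces determine $X_q$ as an image of $\tilde X_0$. They also determine $L^r$ and $L^{r+1}$, and hence $L$ and the triple. The morphism is therefore generically finite onto its image, and $-\lambda$ is big on $Q'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teoproj}]
Put $A_\epsilon=\kappa-\epsilon\lambda$. We show by Noetherian induction that $A_\epsilon$ is ample on each closed subspace $V\subseteq\overline H$ for all small $\epsilon>0$. We may assume that $V$ is integral. Choose $B\to S$ as in Proposition \ref{probig} with image $V$. On $B$, write $A_{\epsilon_0}$ as the sum of an ample and an effective $\bQ$-divisor $E$. Since $\kappa$ is nef, $A_\epsilon-(\epsilon/\epsilon_0)E$ is ample for $0<\epsilon\le\epsilon_0$.

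By induction, $A_\epsilon$ is ample on the image of $E$ for small $\epsilon$. Then $A_\epsilon$ is nef on $B$, and it is big on every subvariety of $B$ not contained in $E$. So its top self-intersection is positive on every subvariety of $V$. We conclude by the Nakai--Moishezon criterion for algebraic spaces \cite[Theorem 3.11]{Kol90}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Scaling the form}\label{secvgit}

The classes $\kappa$ and $\lambda$ do not involve $\eta$, so they are naturally linearized for the action of $\Gm$ on $\overline H$. Let $M$ be a linearized $\bQ$-line bundle and $x\in\overline H$. Denote by $w^-_M(x)$ and $w^+_M(x)$ the weights on the fibers of $M^{-1}$ at $\lim_{s\to0}s\cdot x$ and $\lim_{s\to\infty}s\cdot x$. They are additive in $M$ and take finitely many values.

If $M$ is very ample, choose coordinates in which the action is $[z_i]\mapsto[s^{w_i}z_i]$. Then $w^-_M(x)$ and $w^+_M(x)$ are the least and the greatest $w_i$ with $z_i(x)\ne0$.

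\subsection{Level and core volume}

\begin{dfn}[Level and core volume]\label{dfnlc}
Let $(X,\Delta,\eta)$ be a stable triple of volume $v=L^n/N^n$.
\begin{enumerate}
\item Its \textbf{core volume} is $c=(L^n\cdot X_\eta)/N^n$, where $X_\eta$ is the union of the components on which $\eta\ne0$.
\item On a resolution $\tilde X\to X$, let $D$ be the $\bQ$-divisor such that $\varphi$ identifies $L$ with $N(K_{\tilde X}+D)$. Choose $\tilde X$ so that $D$ has simple normal crossing support. Let $D^{\le1}$ be obtained from $D$ by lowering every coefficient greater than $1$ to $1$. The \textbf{level} is $\ell=v-\vol(K_{\tilde X}+D^{\le1})$.
\end{enumerate}
\end{dfn}

A further blow-up changes $K_{\tilde X}+D^{\le1}$ by an effective exceptional divisor, so $\ell$ is well defined. It is a global counterpart of the volume of an isolated singularity \cite{BdFF}.

In this subsection and the next we assume that $\beta=0$ in \eqref{eqnstar}. Then $k=0$, and $\sX^0$ is the stable limit. For a component $F$ of $\sX^0_0$ put $\vol F=(L_0^n\cdot F)/N^n>0$.

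\begin{lem}\label{lemquant}
In the setting of Proposition \ref{proexist}, the stable triple $\sX_0$ satisfies
$$\ell=\sum_{\ord_F\eta<0}\vol F,\qquad c=\sum_{\ord_F\eta\le0}\vol F,$$
where $F$ runs over the components of $\sX^0_0$. The lattices defined by $\sX$ and $\sX^0$ in the generic fiber of $\kappa$ are related by
$$\kappa(\sX)=\pi^{\mu}\,\kappa(\sX^0),\qquad \mu=\frac1m\sum_F\min(0,\ord_F\eta)\vol F .$$
\end{lem}

\begin{proof}
Let $\hat\sX$ be the normalized graph of the projection $\sX\dashrightarrow\sX^0$ from the vertex. On $\hat\sX$ we have $L=L_0(P)$, where $P$ is the polar divisor of $\sigma$ as a section of $L_0$. Its support is the preimage of $\Sigma$. The components of $P$ map finitely to $\sX^0$, so
$$P=-\frac Nm\sum_F\min(0,\ord_F\eta)\,F .$$
Since $L|_P$ is trivial, $P\cdot\sum_{i=0}^nL^iL_0^{n-i}=P\cdot L_0^n$. This gives the formula for $\kappa$.

By Proposition \ref{proexist}, the components of $\sX_0$ on which $\eta$ vanishes are the $F$ with $\ord_F\eta>0$. They avoid $\Sigma$, so $L=L_0$ on them. This gives the formula for $c$.

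By the same proposition, all components of $\hat\sX_0$ have multiplicity one and are log canonical places of $(\sX^0,\Delta+\sX^0_0)$. So $\hat\sX\to\sX^0$ is crepant and $\hat\sX_0$ is slc. Let $G$ be the normalization of a component of $\hat\sX_0$ not contained in $P$. These components correspond birationally to those of $\sX_0$. Write $L_0|_G=N(K_G+D_0)$, where $D_0$ is the different.

The divisor of Definition \ref{dfnlc} on $G$ is $D=D_0+\frac1NP|_G$. Each component of $P|_G$ lies over the double locus, so it has coefficient one in $D_0$. On a log resolution of $G$, the divisor $D^{\le1}$ therefore exceeds the crepant pull-back of $D_0$ by an effective exceptional divisor. So $G$ contributes $(L_0^n\cdot G)/N^n$ to $\vol(K_{\tilde X}+D^{\le1})$. Summing over $G$ gives $v-\ell=\sum_{\ord_F\eta\ge0}\vol F$.
\end{proof}

In particular, $\ell=0$ if and only if $\Sigma$ is empty. This happens if and only if the underlying pair is stable.

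\begin{lem}\label{lemweights}
For every $x\in\overline H$ we have $w^-_\kappa(x)=\ell(x)/m$ and $w^+_\kappa(x)=c(x)/m$.
\end{lem}

\begin{proof}
Write $x$ as the specialization of a $\bK$-point $y$ coming from $S^\circ$. For $\rho\in\bQ$, after a finite extension, the point $\pi^\rho\cdot y$ extends over $R$. Through the linearization, this extension defines a lattice $M(\rho)$ in the fiber of $M$ at $y$. Write $M(\rho)=\pi^{\mu_M(\rho)}M(0)$.

If $M$ is very ample, then $\mu_M(\rho)=\min_i(\ord z_i(y)+\rho w_i)$ up to a constant. So the right and left derivatives of $\mu_M$ at $0$ are $w^-_M(x)$ and $w^+_M(x)$. By additivity this holds for every $M$. By Lemma \ref{lemquant}, up to a constant,
$$\mu_\kappa(\rho)=\frac1m\sum_F\min(0,\rho+\ord_F\eta)\vol F .$$
Its right and left derivatives at $0$ are $\ell/m$ and $c/m$.
\end{proof}

\subsection{The wall-crossing}
By Lemma \ref{lemweights}, $\ell$ and $c$ take finitely many values on $\overline H$. We call these values the \emph{walls}. Let $\xi$ be the line bundle spanned by $\eta$. It is the trivial bundle on $\cH$, linearized with weight one.

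\begin{teo}\label{teovgit}
Suppose that the zeros of $\eta$ lie in $\lfloor\Delta\rfloor$ for the general member of $T$. Let $t\in(0,v)$ not be a wall. Then $\{\ell<t<c\}$ is open in $\cH$, and
$$\cP(t)=\bigl[\{\ell<t<c\}/\Gm\bigr]$$
is a proper Deligne--Mumford stack. For rational $t$ and $0<\epsilon\ll1$, its coarse space is the GIT quotient of $\overline H$ for the linearization $\kappa-\epsilon\lambda-\frac tm\xi$. In particular, this class is ample on the coarse space.

In the first chamber $\cP(t)$ parameterizes the stable pairs in $\cH$ with a nonzero form. In the last chamber it parameterizes the triples with $\ell<v$ on which $\eta$ vanishes on no component.
\end{teo}

\begin{proof}
We may take $t$ rational. The class $M=\kappa-\epsilon\lambda-\frac tm\xi$ is ample on $\overline H$ by Theorem \ref{teoproj}. By the Hilbert--Mumford criterion, $x$ is semistable if and only if $w^-_M(x)\le0\le w^+_M(x)$, and stable if and only if both inequalities are strict. By Lemma \ref{lemweights}, these weights are $(\ell-t)/m$ and $(c-t)/m$, up to an error $O(\epsilon)$ that is uniform in $x$. So for small $\epsilon$ both conditions are equivalent to $\ell<t<c$. The quotient is thus geometric and projective, and $\cP(t)$ is proper with finite stabilizers.

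In the first chamber the condition reads $\ell=0<c$. In the last it reads $\ell<v=c$.
\end{proof}

The general member of $T$ has $\ell=0$ and $c=v$, so all the $\cP(t)$ are birational. They are related by the wall-crossings of \cite{DH,Tha}. Lemma \ref{lemquant} also gives a recipe for the limit in $\cP(t)$. Order the components of the stable limit by $\ord_F\eta$, and add up their volumes until the total first exceeds $t$. Rescale $\eta$ to have order zero on the last component added. Then adjoin $\eta$ to the log canonical ring and normalize.

\subsection{Simultaneous stable reduction}
We now allow any $T$. Let $\overline M\subset\overline H$ be the locus $\eta=0$; its points are the stable pairs that are limits of members of $T$. Fix a very ample multiple $A$ of $\kappa-\epsilon\lambda$, with coordinates $z_i$ of weights $w_i$, none identically zero on $\overline H$.

A triple whose underlying pair is stable flows to $(X,\Delta,0)$ as $s\to0$. So it has $w^-_A=0$. Since $\overline H$ is irreducible, all $w_i\ge0$. The projection to the coordinates of weight zero is then a morphism $\{w^-_A=0\}\to\overline M$ that extends the map forgetting $\eta$.

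\begin{cor}\label{corres}
Let $B\to\cH$ be a family over a normal variety whose general member is a stable pair, for instance a family as in Example \ref{exaiso} with normal stable general fiber. The rational map $B\dashrightarrow\overline M$ is resolved by a sequence of normalized stack-theoretic weighted blow-ups. Each is centered on the locus where $w^-_A$ is maximal, and each lowers this maximum. In the setting of Theorem \ref{teovgit}, each center lies in the locus of maximal level.
\end{cor}

\begin{proof}
It suffices to work with the map $B\to[\overline H/\Gm]$, so that the $z_i$ are sections of line bundles. Let $w$ be the maximum of $w^-_A$ on $B$, and suppose $w>0$. Consider the Rees algebra generated by the $z_i$ with $w_i<w$, placed in degrees $w-w_i$. Let $B_1$ be the normalization of its stack-theoretic Proj. The center is $\{w^-_A=w\}$.

If $u$ is a local equation of the exceptional divisor, then all $z_i'=u^{w_i-w}z_i$ are regular, and those with $w_i<w$ have no common zero. Off the exceptional divisor we have $[z']=u\cdot[z]$. So the $z_i'$ define a map $B_1\to[\overline H/\Gm]$ on which $w^-_A<w$. After finitely many steps $w^-_A=0$ everywhere. The last assertion follows from Lemma \ref{lemweights}.
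\end{proof}

The centers here need not be smooth. For ADE curves, the resolution of \cite{CML} is finer in this respect, as it has a smooth base and a normal crossing discriminant.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Examples and connections with other work}\label{secex}

\subsection{The Hodge bundle}
Let $\mathcal U_g$ be the stack of reduced, connected, smoothable Gorenstein curves of genus $g\ge2$ with ample dualizing sheaf, with its reduced structure.

\begin{cor}\label{corhodge}
In the total space of the Hodge bundle over $\mathcal U_g$, consider the pairs $(C,\eta)$ such that $\eta$ vanishes at no singular point of $C$ other than a node. They form an open substack, which is a proper Deligne--Mumford stack with projective coarse space.
\end{cor}

\begin{proof}
Call this open substack $\mathcal G$. Take $m=1$ and $\Delta=0$, and let $T$ dominate the Hodge bundle over $\mathcal M_g$. Consider a smoothing $\sX$ of a triple in $\cH$. Near $\{\sigma=0\}$ the fibers are nodal. Elsewhere $\eta$ generates $\omega_{\sX/R}$, by Lemma \ref{lemopen}. So the triple is a Gorenstein curve with $L=\omega^N$. The complete family $S$ therefore maps to $\mathcal G$, and the proof of Theorem \ref{teoproper} shows that $\mathcal G$ is proper and Deligne--Mumford. The map $\mathcal G\to\cH$ is bijective on points and on automorphism groups, so it is finite. Now apply Theorem \ref{teoproj}.
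\end{proof}

\subsection{Strata of differentials and Smyth's spaces}
Let $T$ dominate a component of a stratum of holomorphic differentials, and let $\Delta$ be a reduced divisor of marked points that includes all the zeros. As above, the limits are Gorenstein curves, and the marked points stay smooth and distinct. Comparing degrees on the normalization gives
$$\ell=\sum_p(2\delta_p-r_p)=\sum_p(\mu_p-1),$$
where $p$ runs over the singular points and $r_p$ is the number of branches. So $\cP(t)$ is defined by
$$\sum_p(\mu_p-1)<t<\deg\omega_C(\Delta)|_{C_\eta}.$$
In the first chamber we recover the incidence variety compactification of \cite{BCGGM}, with unordered points.

In genus one, $C_\eta$ is the minimal elliptic subcurve, $c$ is its level in the sense of Smyth, and an elliptic $l$-fold point has $\ell=l$. The condition is then Smyth's $\lfloor t\rfloor$-stability \cite{Smy1}, whose spaces were shown to be projective in \cite{Smy2}.

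\subsection{ADE curves}
Let $B$ be the mini-versal deformation space of an ADE curve singularity $\{f=0\}$ with Milnor number $\mu\ge2$. Complete the fibers by smooth points at infinity, mark these points, and take $\eta=\operatorname{Res}(dx\,dy/f_b)$. Then $v=\mu-1$, and the usual action of $\Gm$ on $B$ rescales $\eta$. Every fiber has $c=v$, and every fiber except the central one has $\ell<v$. So the weighted projective space $\bP(B)$ surjects onto the last of the spaces $\cP(t)$. The first parameterizes the stable tails with their differentials. Theorem \ref{teovgit} connects these two ends of the picture in \cite{CML} through projective moduli spaces of ADE curves.

\subsection{Calabi--Yau pairs and hypersurfaces}
Let $X$ be a projective manifold with trivial canonical bundle, let $\Delta$ be a smooth ample divisor, and let $\eta$ be the volume form. Then $\xi$ is the Hodge line bundle, and the $\cP(t)$ are projective birational models of the moduli space of these pairs. In the last chamber, $\eta$ trivializes the canonical sheaf of every smoothing, and its zero locus as a section of $K_X+\Delta$ is $\Delta$. For instance, the moduli space of K3 surfaces with a smooth ample curve has a projective compactification in which the curve stays nodal and the canonical class stays trivial. The price is that finitely many points off the curve may fail to be slc.

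For a smooth hypersurface $\Delta\subset\bP^n$ of degree $d>n+1$ we have $d(K+\Delta)\sim(d-n-1)\Delta$. Theorem \ref{teovgit} thus applies with $m=d$, and again the general pair determines the form up to a scalar.

\subsection{Earlier work}
Several ideas used here have precedents for curves. The two-sided stability condition is modeled on Smyth's \cite{Smy1}. Ordering components by the vanishing order of a differential appears in the radial alignments of \cite{RSW} and the level graphs of \cite{BCGGM}. That a differential defines a Gorenstein contraction at each level was conjectured by Ranganathan and Wise (see \cite{BB}) and proved by Chen and Chen \cite{CC}. For curves with marked zeros, Proposition \ref{proexist} recovers these contractions on a given smoothing.

The compactification of moduli spaces by deformations of negative weight goes back to Pinkham \cite{Pin}; see \cite{LP} for genus one and \cite{CY} for strata of differentials. The isotrivial degenerations of Gorenstein curves in \cite{CY,TV} are analogous to the two limits of our $\Gm$-action. The new points here are the proper stack containing all these objects at once, its projectivity, and the extension to all dimensions.

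The function $\ord_E\eta$ is the weight function of Kontsevich--Soibelman and Musta\c t\u a--Nicaise \cite{MN}. Projectivity is proved through semipositivity and the Nakai--Moishezon criterion, following \cite{Kol90}; for a related result on branchvarieties see \cite{HFJR}. The use of a $\Gm$-action to factor and resolve birational maps follows \cite{Tha,Wlo}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
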